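\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bn}{\bar\nabla}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The planar balanced excited random walk is recurrent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The balanced excited random walk on $\Z^2$ takes a horizontal simple random walk step on its first departure from each site, and a vertical one on every later departure. We prove that almost surely it visits every site infinitely often, as conjectured by Benjamini, Kozma and Schapira in 2010. We also show that its range at time $n$ has order $n/\log^2 n$.
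\end{abstract}

\maketitle

\section{Introduction}

Benjamini, Kozma and Schapira \cite{BKS} introduced the walk $M(d_1,d_2)$ on $\Z^{d_1+d_2}$. On its first departure from a site it takes a simple random walk step in the first $d_1$ coordinates. On later departures it takes one in the last $d_2$ coordinates. It is trivially transient if $\max(d_1,d_2)\ge3$. They proved that $M(2,2)$ is transient, and conjectured that $M(1,2)$ and $M(2,1)$ are transient and that $M(1,1)$ is recurrent. Transience of $M(1,2)$ was proved by Peres, Schapira and Sousi \cite{PSS}, and that of $M(2,1)$ recently by Peres and Qin \cite{PQ}. We settle the remaining case.

Let $(S_n)$ be the walk $M(1,1)$ started at the origin, and let $R_n=|\{S_0,\dots,S_{n-1}\}|$. This is also the number of horizontal steps among the first $n$ steps. The best previous results are due to Angel, Holmes and Ram\'irez \cite{AHR}. They proved \cite[Theorem 1.1]{AHR} that
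\begin{equation}\label{eq:dich}
\text{almost surely, the set of sites visited infinitely often is $\emptyset$ or $\Z^2$.}
\end{equation}
They also proved that, for any $a_n\to\infty$, with probability tending to one,
\[
n^{4/7}/\log^2n\le R_n\le a_n\,n/\sqrt{\log\log n}.
\]
Recurrence is known for two related planar models: certain horizontal--vertical walks (Chan \cite{Chan}), and the variant in which later departures are steps of planar simple random walk (Qin \cite{Qin}).

\begin{theorem}\label{thm:rec}
Almost surely, $M(1,1)$ visits every site of $\Z^2$ infinitely often.
\end{theorem}

\begin{theorem}\label{thm:range}
There are constants $c,C>0$ such that for all $n\ge2$ and $\lambda>0$,
\[
\frac{cn}{\log^2n}\le \E R_n\le\frac{Cn}{\log^2n}
\qquad\text{and}\qquad
\PP\Big(R_n\le\frac{\lambda n}{\log^2n}\Big)\le C\lambda^{1/3}.
\]
Moreover $\log R_n/\log n\to1$ almost surely.
\end{theorem}

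Theorem \ref{thm:rec} completes the classification of the family: $M(d_1,d_2)$ is recurrent if $d_1=d_2=1$ and transient otherwise. In \cite{AHR} the exponent of the range was estimated numerically as about $0.78$, and proving that it exists and that it is less than $1$ were posed as Open Problems 1.3 and 1.7. Theorem \ref{thm:range} shows that it exists and equals $1$.

\subsection*{Idea of the proof}
Run many walkers through the same stacks of instructions. Let $u(z)$ count the vertical departures from $z$, and let $h$ be the indicator of the \emph{holes}, the sites with no departure. Then $uh=0$, and conservation of mass reads $\Delta_2u-\Delta_1h=\text{noise}+\text{sources}$. Without the right side this system is rigid: if holes are spread throughout a box, then $u$ is negligible inside it. We show that rigidity survives the noise once the aspect ratio of the box exceeds a large multiple of the logarithm of its area (Sections \ref{sec:noise} and \ref{sec:rigid}).

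Roughly, then, as long as holes have positive density, a walker leaves an $\ell\times C\ell\log\ell$ box horizontally with probability bounded below. One walker per box uses up the horizontal instruction at a fraction of order $1/\log\ell$ of the sites. These fractions are not summable over geometric scales $\ell$, so holes cannot keep a positive density. On the other hand, loop erasures are thin (Section \ref{sec:LE}), so the walkers can be placed in such a way that nearly all the instructions they use lie on erased loops. A site from which the walk never returns lies on no such loop. Hence these sites have density zero (Section \ref{sec:main}).

Stacks of instructions go back to Diaconis and Fulton \cite{DF} and were used for this model in \cite{AHR}. Our use of erased loops is modelled on Wilson's cycle popping \cite{W}. Lemma \ref{lem:noise} is an analogue of the matching theorems of Ajtai, Koml\'os and Tusn\'ady \cite{AKT} and of Shor (see \cite{Tal}), and the upper bound on the range is an analogue of the lower bound in \cite{AKT}. Lemma \ref{lem:energy} is a discrete estimate of compensated compactness type \cite{Tar}.

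Besides \eqref{eq:dich} we use only classical results. These include the Burkholder--Davis--Gundy (BDG) inequality $\E\sup_k|M_k|^p\le C_p\E\big(M_0^2+\sum_k(M_{k+1}-M_k)^2\big)^{p/2}$ for martingales and $p\ge2$. For Theorem \ref{thm:range} we also use the weak type $(1,1)$ bound for second-order Riesz transforms \cite{St}.

\subsection*{Notation}
Constants $c,C$ are absolute unless indicated. For $f:\Z^2\to\R$ put
\[
\nabla_if=f(\cdot+e_i)-f,\quad \bn_if=f-f(\cdot-e_i),\quad \Delta_i=\bn_i\nabla_i,\quad D_i=\nabla_i+\bn_i .
\]
We drop the index for functions of one variable. Norms and inner products refer to counting measure, and $f(B)=\sum_{z\in B}f(z)$.

A \emph{box} is a set $Q=o+([-L,L)\times[-H,H))\cap\Z^2$, where $o\in\Z^2$ and the half-sides $64\le L\le H$ are powers of two. We write
\[
N=H/L,\qquad \tau=\log_2|Q|,
\]
and $\frac12Q,\frac34Q,\frac78Q$ for the dilates about $o$. For a power of two $m\le L$, the \emph{$m$-cells} of $Q$ are the $m^2$ congruent rectangles obtained by cutting each side into $m$ equal parts.

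\section{Stacks and circulations}\label{sec:stacks}

Give each site a stack of arrows. The first is $\pm e_1$, all the others are $\pm e_2$, and all signs are independent and fair. A walker leaves a site along the first unread arrow there. A single walker started at $0$ has the law of $S$.

In a \emph{run}, finitely many walkers move one after another through the same stacks. Each is started and stopped according to the arrows read so far. In all our runs the total number of steps has finite mean. Let $\rho(z)\in\{0,1\}$ and $u(z)$ be the numbers of horizontal and vertical departures from $z$, and let $\xi(z)$ and $\eta(z)$ be the sums of their respective signs. Put $h=1-\rho$, and let $\Sigma$ be the sum over the walkers of $\delta_{\rm end}-\delta_{\rm start}$. Summing $f(z\pm e_i)-f(z)=\frac12\Delta_if(z)\pm\frac12D_if(z)$ over all steps gives the second of the two identities
\begin{equation}\label{eq:main}
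uh=0,\qquad \Delta_2u-\Delta_1h=D_1\xi+D_2\eta+2\Sigma .
\end{equation}
For deterministic $f$, the sums $\langle f,\xi\rangle$ and $\langle f,\eta\rangle$ are terminal values of martingales with quadratic variations $\langle f^2,\rho\rangle$ and $\langle f^2,u\rangle$.

A finitely supported function $n:\Z^2\to\{0,1,\dots\}$ selects the first $n(z)$ arrows at each site $z$. Call $n$ a \emph{circulation} if, for every $z$, exactly $n(z)$ of the selected arrows point to $z$.

\begin{lemma}\label{lem:circ}
If $n$ is a circulation, then a single walker started at $z$ in the unread stacks returns to $z$ at least $n(z)$ times.
\end{lemma}

\begin{proof}
Consider the first time the walker is about to use an unselected arrow, say at $z'$. This is its visit number $n(z')+1$ to $z'$. It has arrived there only along selected arrows, hence at most $n(z')$ times. So $z'=z$, and it has returned $n(z)$ times.
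\end{proof}

The main work is to prove the following.

\begin{proposition}\label{prop:return}
Almost surely, $S$ returns to the origin at least once.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:rec} from Proposition \ref{prop:return}]
The pointwise maximum of two circulations is a circulation, since at each site its inflow is at least its outflow, and the totals agree. So the supremum $n^*$ of all circulations is an increasing limit of circulations. It has equal (possibly infinite) inflow and outflow at every site, and it is a translation-equivariant function of the stacks. The arrows used by a single walker up to its first return form a circulation. By the proposition, $n^*\ge1$ everywhere almost surely.

We now argue as in \cite[Section 3]{AHR}. Every stack contains infinitely many arrows in each vertical direction, so $n^*$ is either finite on the whole column $x=0$ or infinite on the whole column. Let $E$ be the first event. On $E$, let $J(y)$ be the net flow of $n^*$ from $(0,y)$ to $(0,y+1)$, and put $J=0$ off $E$. The sequence $J$ is stationary, so the variables $J(y)-J(0)$ are tight. On $E$ we have $J(y)-J(y-1)=\chi_y-1$, where $\chi_y$ counts the first arrows at $(\pm1,y)$ that point to $(0,y)$. The $\chi_y$ are independent Binomial$(2,\frac12)$ variables, so $|\sum_{i=1}^y(\chi_i-1)|\to\infty$ in probability. Hence $\PP(E)=0$.

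Thus $n^*(0)=\infty$ almost surely. By Lemma \ref{lem:circ} the origin is visited infinitely often, and \eqref{eq:dich} finishes the proof.
\end{proof}

\section{Decomposing the noise}\label{sec:noise}

Fix a box $Q$. For functions $a,b,d$ supported in $Q$ write
\[
\cL(a,b,d)=\Delta_1a+\bn_1\nabla_2b+\Delta_2d .
\]
Equations will be required only on $\frac78Q$, so we may always restrict functions to $Q$. Define a seminorm by
\[
\|F\|_Q=\inf\Big\{\|a\|_\infty+\frac{\|b\|_2}{N|Q|^{1/2}}+\frac{\|d\|_1}{N^2|Q|}\ :\ F=\cL(a,b,d)\text{ on }\tfrac78Q\Big\}.
\]

On an interval of length $2^n$ consider the orthonormal Haar basis. Give level $i$ to the nonconstant functions whose support has length $2^i$, and level $n+1$ to the constant function. The products $\psi_P=\phi\otimes\phi'$ of Haar functions on the two sides of $Q$ form an orthonormal basis of $\ell^2(Q)$. We index them by their supports $P$, each regarded as carrying its pair of levels $(i,j)$. The rectangles with given levels partition $Q$, and $\psi_P^2=\one_P/|P|$. For a random function $F$ put $F_P=\langle F,\psi_P\rangle$ and
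\[
[F]_p=\max_{i,j}\ \E\sum_{P\text{ of levels }(i,j)}|P|\,|F_P|^p .
\]
In a run, $\xi_P$ has quadratic variation $\rho(P)/|P|\le1$, and $\eta_P$ has quadratic variation $u(P)/|P|$. By BDG,
\begin{equation}\label{eq:coef}
[\xi]_2+[\xi]_8\le C\,\E\rho(Q),\qquad [\eta]_2\le\E u(Q).
\end{equation}

\begin{lemma}\label{lem:noise}
The following hold, and also hold with $\bn_i$ in place of $D_i$.
\begin{enumerate}
\item[(a)] If $[F]_2,[F]_8\le\mu$ and $0<\varepsilon\le1$, then $D_1F=\cL(a,b,0)$ on $\frac78Q$, with
\[
\|a\|_\infty\le\varepsilon,\qquad \E\|a\|_2^2\le C\mu,\qquad \E\|b\|_2^2\le C\varepsilon^{-2}\tau^2\mu .
\]
\item[(b)] If $[F]_2\le\nu$ and $\theta_0>0$, then $D_2F=\cL(0,b,d)$ on $\frac78Q$, with
\[
\E\|b\|_2^2\le C\tau\nu/\theta_0,\qquad \E\|d\|_2^2\le C\tau\nu\theta_0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $F=\nabla_1a+\nabla_2b$ on $Q$, except on its last row and column. Then on a neighbourhood of $\frac78Q$,
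\begin{equation}\label{eq:div}
\bn_1F=\cL(a,b,0),\qquad \bn_2F=\cL\big(0,a(\cdot+e_1-e_2),b\big).
\end{equation}
Also $D_iF$ is the sum of $\bn_iF$ and its shift by $e_i$. So it suffices to find suitable decompositions of this form.

For a Haar function $\phi$ let $T\phi(x)=\sum_{x'<x}\phi(x')$, restricted to the support of $\phi$. Put $a_P=F_P\,T\phi\otimes\phi'$ and $b_P=F_P\,\phi\otimes T\phi'$. Away from the last row and column of $Q$ we have $F_P\psi_P=\nabla_1a_P=\nabla_2b_P$. For each $P$ we will either put $a_P$ into $a$ or put $b_P$ into $b$.

The \emph{sector} $\theta\in2^{\Z}$ consists of the $P$ with $2^{j-i}=\theta$. It comprises at most $\tau$ nested partitions of $Q$. In this sector
\[
|a_P|\le Cs_P\one_P,\qquad |b_P|\le C\theta s_P\one_P,\qquad\text{where } s_P=\theta^{-1/2}|F_P| .
\]
The $a_P$ of one sector are orthogonal, because two of them have either different factors $\phi'$ or disjoint supports. The same holds for the $b_P$. Hence sums over any random subset of the sector satisfy
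\begin{equation}\label{eq:sector}
\E\Big\|\sum a_P\Big\|_2^2\le C\tau\theta^{-1}[F]_2,\qquad
\E\Big\|\sum b_P\Big\|_2^2\le C\tau\theta\,[F]_2 .
\end{equation}
For (b), use $a_P$ when $\theta\ge\theta_0$ and $b_P$ otherwise. Sum \eqref{eq:sector} over the sectors by Minkowski's inequality, and apply \eqref{eq:div}.

For (a), let $\theta_0=\tau/\varepsilon^2$. In the sectors $\theta<\theta_0$ use $b_P$. By \eqref{eq:sector} their total has mean square norm at most $C\varepsilon^{-2}\tau^2\mu$. For $\theta\ge\theta_0$ put $\varepsilon_\theta=c\,\varepsilon(\theta_0/\theta)^{1/6}$, with $c$ so small that $\sum_\theta\varepsilon_\theta\le\varepsilon/2$.

Fix such a sector. Let $a^{(i)}$ be the sum of its $a_P$ with first level at least $i$. \emph{Accept} a rectangle $P$ of first level $i$ if $\max_{P'}|a^{(i')}|\le\varepsilon_\theta$ for every $P'\supseteq P$ in the sector with first level $i'\ge i$. Let $a_\theta$ be the sum of $a_P$ over accepted $P$, and $b_\theta$ the sum of $b_P$ over the others. At each site $a_\theta$ is zero or equals the partial sum at the last accepted level, so $|a_\theta|\le\varepsilon_\theta$. Together with \eqref{eq:sector}, this gives both bounds on $a$.

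It remains to bound $b_\theta$. Put $G=(\sum_Ps_P^2\one_P)^{1/2}$ and $M=G+\max_i|a^{(i)}|$. For fixed $x$, the functions $a^{(i)}(x,\cdot)$, with $i$ decreasing, are partial sums of a Haar series. They thus form a martingale for the uniform measure on the vertical side of $Q$. Applying BDG in the variable $y$, and then H\"older's inequality, gives
\[
\E\|M\|_8^8\le C\,\E\|G\|_8^8\le C\tau^3\,\E\sum_P|P|s_P^8\le C(\tau/\theta)^4\mu .
\]
If $P''\supseteq P'$ have first levels $i''\ge i'$, then $a_{P''}$ oscillates on $P'$ by at most $C2^{i'-i''}s_{P''}$. So $\max_{P'}|a^{(i')}|\le CM(z)$ for every $z\in P'$. Therefore $CM>\varepsilon_\theta$ throughout every rejected rectangle. By orthogonality,
\[
\E\|b_\theta\|_2^2\le C\theta^2\,\E\sum_zM(z)^2\one_{\{CM(z)>\varepsilon_\theta\}}
\le C\theta^2\varepsilon_\theta^{-6}(\tau/\theta)^4\mu
\le C\varepsilon^{-2}\tau^2\mu\,\frac{\theta_0}{\theta}.
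\]
Summing over the sectors by Minkowski's inequality proves (a).
\end{proof}

\begin{corollary}\label{cor:noise}
Suppose $[F]_2,[F]_8\le C_0|Q|$ and $[F']_2\le C_0N^2|Q|$. Then for $0<\varepsilon\le1$,
\[
\PP\big(\|D_1F+D_2F'\|_Q\ge\varepsilon\big)\le C\varepsilon^{-2}\sqrt{\tau/N},
\]
where $C$ depends only on $C_0$. The same holds with $\bn_i$ in place of $D_i$.
\end{corollary}

\begin{proof}
We may assume $\tau\le N$. Apply (a) with $\varepsilon/2$ and (b) with $\theta_0=N$. Since $\|d\|_1\le|Q|^{1/2}\|d\|_2$, the last two terms in the definition of $\|\cdot\|_Q$ have total mean at most $C\varepsilon^{-1}\sqrt{\tau/N}$. Now use Markov's inequality.
\end{proof}

\section{Rigidity}\label{sec:rigid}

This section is deterministic. Fix a smooth even nonnegative function $\alpha_0$ supported in $[-1,1]$, with $\alpha_0(0)>0$. For an integer $r\ge1$ let $\alpha$ be the probability on $\Z$ proportional to $\alpha_0(\cdot/r)$, so that $|\nabla^k\alpha|\le Cr^{-1-k}$ for $k=0,1,2$. Let $A$ be convolution with $\alpha$ in the variable $y$.

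Given a box $Q$, fix cutoffs $\varphi(x),\zeta(y)\in[0,1]$ such that $\chi=\varphi^2\zeta^2$ equals $1$ on $\frac12Q$ and vanishes off $\frac34Q$, with $|\nabla\varphi|\le C/L$, $|\nabla\zeta|\le C/H$ and $|\Delta\zeta|\le C/H^2$.

\begin{lemma}\label{lem:energy}
Let $1\le r\le H/16$. Suppose $V,W,b$ are supported in $Q$ and $\Delta_2V-\Delta_1W=\bn_1\nabla_2b$ on $\frac78Q$. Then there is a function $e$ with $\|e\|_p\le C(r/H)\|W\|_p$ for $p=2,\infty$, such that
\[
\big\langle\chi\,(AW-W)+e,\,V\big\rangle\le C(r/L)^2\|W\|_2^2+C\|b\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $\cK$ be convolution in $y$ with $k(y)=\sum_{y'>|y|}(y'-|y|)\alpha(y')$. This kernel is supported in $[-r,r]$ and satisfies $0\le k\le r$, $|\nabla k|\le1$ and $\Delta k=\alpha-\delta_0$. Its Fourier transform $(1-\hat\alpha(\omega))/(2-2\cos\omega)$ is nonnegative. So $(g,g')_{\cK}=\sum_yg\,\cK g'$ is a positive semidefinite form on functions of $y$. Its seminorm satisfies
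\begin{equation}\label{eq:K}
|g|_{\cK}^2\le Cr^2\|g\|_2^2,\qquad |\nabla g|_{\cK}^2=\langle g,g-Ag\rangle\le2\|g\|_2^2 .
\end{equation}

Test the equation against $f=\varphi^2\zeta\,\cK(\zeta W)$. We use the product rule $\Delta(\zeta g)=\zeta\Delta g+\nabla\zeta\,\nabla g+\bn\zeta\,\bn g+g\Delta\zeta$, and replace $A(\zeta W)$ by $\zeta AW$. This gives
\[
\Delta_2f=\chi\,(AW-W)+e,\qquad |e(x,y)|\le\frac CH\sum_{|y'-y|\le r+1}|W(x,y')| .
\]
So $e$ obeys the stated bounds, and $\langle f,\Delta_2V\rangle$ is the left side of the claimed inequality.

Regard $G_x=\zeta W(x,\cdot)$, $F_x=\varphi(x)G_x$ and $B_x=\zeta\nabla_2b(x,\cdot)$ as functions of $y$, and let $\nabla$ now act on the index $x$. Summation by parts gives
\begin{equation}\label{eq:sbp}
\langle f,\Delta_1W+\bn_1\nabla_2b\rangle=-\sum_x\big(\nabla(\varphi F)_x,\ \nabla G_x+B_x\big)_{\cK}.
\end{equation}
Direct expansion shows that
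\begin{align*}
\big(\nabla(\varphi F)_x,\nabla G_x\big)_{\cK}&=|\nabla F_x|_{\cK}^2-(\nabla\varphi(x))^2\,(G_x,G_{x+1})_{\cK},\\
\nabla(\varphi F)_x&=\varphi(x+1)\nabla F_x+\nabla\varphi(x)\,F_x .
\end{align*}
Since $-|\nabla F_x|_{\cK}^2+|\nabla F_x|_{\cK}|B_x|_{\cK}\le\frac14|B_x|_{\cK}^2$, the quantity \eqref{eq:sbp} is at most
\[
C\sum_x\big(L^{-2}|G_x|_{\cK}^2+|B_x|_{\cK}^2\big).
\]
Finally, $B=\nabla_2(\zeta b)-(\nabla\zeta)\,b(\cdot+e_2)$, so \eqref{eq:K} and $r\le H$ give the claim.
\end{proof}

\begin{lemma}[Rigidity]\label{lem:rigid}
For every $\delta\in(0,1]$ there are $\varepsilon\in(0,1)$ and a power of two $m$ with the following property. Let $Q$ be a box with $L\ge m$. Let $u\ge0$ and $0\le h\le1$ satisfy $uh=0$, and suppose that
\begin{enumerate}
\item[(i)] $h$ has average at least $\delta$ on every $m$-cell of $Q$;
\item[(ii)] $u(Q)\le20N^2|Q|$;
\item[(iii)] $\|\Delta_2u-\Delta_1h\|_Q<\varepsilon$.
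\end{enumerate}
Then $u(\frac12Q)\le10^{-5}N^2|Q|$.
\end{lemma}

\begin{proof}
Take $a,b,d$ witnessing (iii), and put $V=u-d$ and $W=h+a$ on $Q$. These satisfy the equation of Lemma \ref{lem:energy}, and $|W|\le2$. Let $r=\sigma H$, where $\sigma\le1/16$ is a power of $\frac12$ to be chosen. We will take $\varepsilon\le\delta/4$ and $m\ge1/\sigma$.

We claim that $AW\ge\delta/2$ on $\frac34Q$ if $m$ is large in terms of $\sigma$ and $\delta$. Fix a row $y$ of $\frac34Q$ and put $F(x)=AW(x,y)$, $p(x)=A\Delta_2V(x,y)$ and $q(x)=A\nabla_2b(x,y)$. On the horizontal side of $\frac34Q$ we have $\bn(\nabla F+q)=p$. Moreover
\[
\|p\|_1\le Cr^{-3}\|V\|_1\le C_\sigma/L,\qquad \|q\|_2^2\le Cr^{-3}\|b\|_2^2\le C_\sigma/L .
\]
Thus $\nabla F+q$ oscillates by at most $C_\sigma/L$ on that side. Its average there is at most $C_\sigma/L$ in absolute value, by $|F|\le2$ and Cauchy--Schwarz. Hence $|\nabla F+q|\le C_\sigma/L$, and
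\[
|F(x)-F(x')|\le C_\sigma\big(|x-x'|/L\big)^{1/2}.
\]
Replacing $\alpha(y-\cdot)$ by its averages over the vertical sides of the cells changes it by at most $C_\sigma/m$ in $\ell^1$. So by (i), the average of $F$ over the horizontal side of a cell is at least $\delta-\varepsilon-C_\sigma/m$. Hence $F\ge\frac34\delta-C_\sigma m^{-1/2}$, which proves the claim.

Where $u>0$ we have $W=a\le\delta/4$. So $\chi(AW-W)u\ge\frac\delta4\chi u$, and Lemma \ref{lem:energy} yields
\[
\tfrac\delta4\,u(\tfrac12Q)\le C\sigma u(Q)+C\|d\|_1+C\sigma^2N^2|Q|+C\|b\|_2^2\le C(\sigma+\varepsilon)N^2|Q| ,
\]
with $C$ absolute. Choose $\sigma$ and $\varepsilon$ small, and then $m$ large.
\end{proof}

\section{Loop erasures are thin}\label{sec:LE}

A \emph{controlled walk} chooses before each step, as a function of its path so far, whether to move horizontally or vertically. It then moves with a fair sign. Start it at the centre of a box $Q$, and stop it at the first time $T$ when its horizontal displacement is $\pm L$ or its vertical displacement is $\pm H$. Erase its loops in chronological order. A step \emph{survives} if it is never erased. The \emph{debris} of the walk is the set of starting sites of surviving steps, a subset of $Q$. In this section $S$ denotes the controlled walk, and the centre of $Q$ is $0$.

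If the step from time $t$ to time $t+1$ survives, then
\begin{equation}\label{eq:survive}
S_{t+1},\dots,S_T\text{ avoid the loop erasure of }(S_0,\dots,S_t),
\end{equation}
since a visit to that path would erase the step. In particular, a surviving step is the last departure from its site.

\begin{lemma}\label{lem:LE}
There are absolute constants $c,C>0$ such that for every controlled walk, every box $Q$ and every power of two $n\le L$, the expected fraction of the $n$-cells of $Q$ that contain debris is at most $Cn^{-c}$.
\end{lemma}

The proof is a dichotomy. If the two coordinates move at steady rates on many time scales, the walk encircles its past and erases it. If they do not, a Hellinger-type estimate shows that the path covers little area.

\begin{proof}
Let $M=1000$, let $k$ be the largest integer with $M^{4k}\le n$, and put $m=M^{2k}$. It suffices to prove the bound $Ce^{-ck}$ for large $k$. Take the horizontal and vertical steps from two independent simple random walks $X$ and $Y$. At any stopping time their unused parts are independent simple random walks, independent of the past. After time $T$, continue with horizontal steps only. Put
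\[
w=\lceil kL^2/m\rceil,\qquad v=\lceil H^2/m^2\rceil .
\]
Both are at least $n$.

\emph{Step 1: a tree of time intervals.}
Cut time after horizontal steps number $w,2w,\dots,mw$. The resulting $m$ intervals are the leaves of an $M$-ary tree of depth $2k$, whose nodes are unions of consecutive leaves. A node $I$ of height $j$ contains $M^jw$ horizontal steps. Let $\beta(I)$ be its number of vertical steps.

Let $\cG$ be the event that all of the following hold:
\begin{itemize}
\item $X$ reaches $\pm L$ within $kL^2$ steps, and $Y$ reaches $\pm H$ within $kH^2$ steps;
\item $X$ oscillates by at most $k\sqrt w$ on $[iw,(i+1)w]$ for each $0\le i<m$;
\item $Y$ oscillates by at most $k\sqrt{(i'-i)v}$ on $[iv,i'v]$ for all $0\le i<i'\le km^2$.
\end{itemize}
Exit times have exponential tails, and each of the at most $e^{Ck}$ oscillation bounds fails with probability at most $Ce^{-ck^2}$. So $\PP(\cG^c)\le Ce^{-ck}$.

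On $\cG$ the leaves cover $[0,T]$ and $\beta(\text{root})\le kH^2$. The path during a leaf $I$ then fits in a rectangle of size $k\sqrt w\times k\sqrt{\beta(I)+2v}$. So it meets at most a fraction
\begin{equation}\label{eq:leaf}
Ck^3\big(\pi(I)+m^{-3/2}\big),\qquad\text{where }\pi(I)=H^{-1}\sqrt{\beta(I)/m},
\end{equation}
of the cells. The terms $m^{-3/2}$, and the leaves with $\beta(I)<v$, contribute at most $Ck^3m^{-1/2}$ in total. By Cauchy--Schwarz, on $\cG$ every set $\cE$ of leaves satisfies
\begin{equation}\label{eq:CS}
\sum_{I\in\cE}\pi(I)\le\sqrt{k|\cE|/m}.
\end{equation}

\emph{Step 2: unsteady nodes.}
Call an internal node $I$ \emph{steady} if its children have positive values of $\beta$, any two of which have ratio at most $1+1/M$. Summing over the children $I'$ of any node $I$, we have $\sum_{I'}\sqrt{\beta(I')/M}\le\sqrt{\beta(I)}$. By compactness and the equality case of Cauchy--Schwarz, for unsteady $I$ the right side can be multiplied by an absolute constant $\gamma\in(0,1)$. Let $U(I)$ be the number of unsteady ancestors of a leaf $I$. Induction over the tree gives $\sum_I\gamma^{-U(I)}\pi(I)\le\sqrt k$ on $\cG$. So for any $c_1>0$, on $\cG$,
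\begin{equation}\label{eq:unsteady}
\sum_{I:\ U(I)\ge c_1k}\pi(I)\le\gamma^{c_1k}\sqrt k .
\end{equation}

\emph{Step 3: enclosed leaves.}
Let $A_0$ be a large absolute constant, chosen in Step 4. Call a leaf $I$ \emph{enclosed} if, after the end of $I$ and before time $T$, the walk traces a closed loop of width at most $300A_0\sqrt{M^kw}$ that surrounds all the sites visited during $I$. If an enclosed leaf contains a surviving step, then by \eqref{eq:survive} the loop also surrounds $0$. So the debris of all enclosed leaves lies in the strip $|x|\le300A_0\sqrt{M^kw}$. This strip meets at most a fraction $Ce^{-ck}$ of the cells.

Fix a leaf $I$, and let $I_j$ be its ancestor of height $j$, with $I_0=I$. Call $j\in\{0,\dots,k-1\}$ \emph{initial} if $I_j$ is the first child of $I_{j+1}$. This means that digit $j$ of the index of $I$ in base $M$ is zero. So all but a fraction $e^{-ck}$ of the leaves have at least $k/(2M)$ initial levels. We will find $c_1>0$ such that each of these leaves satisfies
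\begin{equation}\label{eq:claim}
\PP\big(\cG,\ \beta(I)\ge v,\ U(I)<c_1k,\ I\text{ is not enclosed}\big)\le Ce^{-ck}.
\end{equation}
The set $\cE$ of non-enclosed leaves with $\beta\ge v$ and $U<c_1k$ then has $\E[|\cE|;\cG]\le Cme^{-ck}$. The lemma follows from \eqref{eq:leaf}, \eqref{eq:CS}, \eqref{eq:unsteady} and Jensen's inequality.

\emph{Step 4: most levels are tame.}
Let $\sigma$ be the starting time of $I$ and $\sigma_j$ the final time of $I_j$. Put $w_j=M^jw$ and $\beta_j=\beta(I_j)$. Call $j$ \emph{tame} if during $[\sigma,\sigma_j]$ the walk stays within horizontal distance $A_0\sqrt{w_j}$ and vertical distance $A_0\sqrt{\beta_j}$ of $S_\sigma$.

Let $Y'$ be the unused vertical walk at time $\sigma$. Put $V_i=(4^iv)^{-1/2}\max_{t\le4^iv}|Y'_t|$ for $0\le i\le\lceil\log_4(km^2)\rceil$. Splitting $Y'$ at the times $4^iv$ gives $V_i\le\sum_{i'\le i}2^{i'-i}E_{i'}$, with independent $E_i\ge0$ satisfying $\E e^{E_i}\le C$. Hence, for an absolute constant $C_1$, we have $\sum_iV_i\le C_1k$ with probability at least $1-e^{-k}$.

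Work on $\cG\cap\{\beta(I)\ge v\}$. For each $j$ let $i(j)$ be the least $i$ with $4^iv\ge\beta_j$. If $j$ violates the vertical condition, then $V_{i(j)}>A_0/2$. The map $j\mapsto i(j)$ is injective on the levels with $I_{j+1}$ steady, since these have $\beta_{j+1}\ge M\beta_j/2$. So at most $2C_1k/A_0$ of these levels violate the vertical condition. The same argument, with $w$ in place of $v$, handles the horizontal condition. We can therefore fix $A_0$ so that, outside an event of probability $2e^{-k}$, at most $k/(8M)$ levels $j$ with $I_{j+1}$ steady fail to be tame.

Call $j$ a \emph{trial} if it is initial and tame and $\beta_j\ge v$. This is decided at time $\sigma_j$. If $c_1\le1/(8M)$, then on the event in \eqref{eq:claim} there are at least $k/(4M)$ trials, apart from the exceptional event above.

\emph{Step 5: trials succeed with positive probability.}
Say that trial $j$ \emph{succeeds} if $I_{j+1}$ is unsteady, or if $I$ is enclosed by a loop traced during $I_{j+1}$. This is decided at time $\sigma_{j+1}$. Let $\Gamma=(\Gamma_1,\Gamma_2)$ be the polygonal path through
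\[
(0,0),\ (100,0),\ (100,100),\ (-100,100),\ (-100,-100),\ (50,-100),\ (50,50),
\]
parametrized by arc length on $[0,900]$ and constant afterwards. Let $X'',Y''$ be the unused walks at time $\sigma_j$. Since $w_j,\beta_j\ge n$ are large, Donsker's theorem shows that with conditional probability at least an absolute constant $c_2>0$,
\[
\Big|\frac{X''_t}{A_0\sqrt{w_j}}-\Gamma_1\Big(\frac t{w_j}\Big)\Big|\le1\quad(t\le Mw_j),\qquad
\Big|\frac{Y''_t}{A_0\sqrt{\beta_j}}-\Gamma_2\Big(\frac t{\beta_j}\Big)\Big|\le1\quad(t\le M\beta_j).
\]

Suppose this happens and $I_{j+1}$ is steady. Let $sw_j$ and $s'\beta_j$ be the numbers of horizontal and vertical steps taken since $\sigma_j$. During the $900$ children of $I_{j+1}$ that follow $I_j$, the clock $s$ runs from $0$ to $900$, and steadiness gives $|s-s'|\le2$. So the walk, centred at $S_{\sigma_j}$ and rescaled as above, stays within distance $5$ of $\Gamma(s)$. Its part following the last segment of $\Gamma$ must meet its part following the first segment. The resulting loop winds once around $[-2,2]^2$, and by tameness this square contains the rescaled sites of $I$. The loop is completed before time $T$, because the last child of $I_{j+1}$ contains a vertical step. So $I$ is enclosed.

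Thus each trial succeeds with conditional probability at least $c_2$. Take $c_1=c_2/(8M)$. By Azuma's inequality, the probability of at least $k/(4M)$ trials and fewer than $c_1k$ successes is at most $e^{-ck}$. If $I$ is not enclosed, each success gives a different unsteady ancestor of $I$. This proves \eqref{eq:claim}.
\end{proof}

\section{Proof of Proposition \ref{prop:return}}\label{sec:main}

Let $Z$ be the set of sites $z$ such that a single walker started at $z$ in the unread stacks never returns to $z$. It is a translation-equivariant function of the stacks, hence stationary and ergodic. Suppose for a contradiction that $\PP(0\in Z)=2\delta>0$.

Take $\varepsilon$ and $m$ from Lemma \ref{lem:rigid}, and put $\kappa=\varepsilon/2000$. We will choose large powers of two $\lambda,\Theta,J,t_0$, in this order. The notation $o(1)$ refers to $t_0\to\infty$ with the other parameters fixed.

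\subsection{A run on many scales}
For $1\le j\le J$ put $t_j=4^jt_0$ and $K_j=\Theta^2t_j$. \emph{Block $j$} consists of the integer scales $s\in(t_j,2t_j]$. For such $s$ put
\[
\ell_s=\lambda^s,\qquad g_s=K_j\ell_s .
\]
The \emph{$s$-boxes} are the boxes of the grid with half-sides $\ell_s,g_s$ and a corner at the origin. The \emph{windows} of block $j$ are defined likewise, with half-sides $\lambda^{3t_j}$ and $\Theta t_j\lambda^{3t_j}$. Let $\Lambda$ be a finite rectangle that is tiled by each of these grids.

Go through the scales of all blocks in decreasing order. At scale $s$, go through the $s$-boxes $B\subset\Lambda$ in a fixed order. If $B$ contains debris of an earlier walker, call it \emph{blocked} and do nothing. Otherwise start a walker at the centre of $B$ and stop it as in Section \ref{sec:LE}. It reads arrows only in $B$, and given the past it is a controlled walk. Let $(X_B,Y_B)$ be its displacement, or $(0,0)$ if $B$ is blocked. Let $\cD$ be the union of the debris of all the walkers.

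If $s<s'$, each $s$-box lies in a single $\lambda^{s'-s}$-cell of an $s'$-box. By Lemma \ref{lem:LE} we can fix $\lambda$ so that, for every $s$,
\begin{equation}\label{eq:blocked}
\E[\text{fraction of the $s$-boxes that are blocked}]\le C\sum_{i\ge1}\lambda^{-ci}\le\kappa .
\end{equation}
The same lemma with $n=\ell_s$ gives
\begin{equation}\label{eq:debris}
\E|\cD|\le C|\Lambda|\sum_{s>t_0}\lambda^{-cs}=o(1)\,|\Lambda| .
\end{equation}

No walker departs from the debris of an earlier one. So each surviving step uses the last arrow ever read at its site. The other arrows that are read therefore form initial segments of the stacks. They also form a union of loops, so they are a circulation. By Lemma \ref{lem:circ}, no arrow is read at a site of $Z\setminus\cD$. Thus at every stage of the run,
\begin{equation}\label{eq:holes}
h\ge\one_Z-\one_{\cD}.
\end{equation}

\subsection{A block with few horizontal exits}
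The expected numbers of horizontal and vertical steps of the walker in an $s$-box $B$ are $\E X_B^2$ and $\E Y_B^2$. In block $j$,
\begin{equation}\label{eq:sizes}
\ell_s^2=|B|/(4K_j),\qquad g_s^2=K_j|B|/4 .
\end{equation}
Let $p_j$ be the expected fraction of $s$-boxes with $|X_B|=\ell_s$, averaged over the scales of block $j$. The expected number of horizontal steps in this block is at least $p_jt_j|\Lambda|/(4K_j)=p_j|\Lambda|/(4\Theta^2)$. Each site has only one horizontal arrow, so $\sum_jp_j\le4\Theta^2$. Take $J\ge4\Theta^2/\kappa$ and fix a block $j$ with
\begin{equation}\label{eq:pj}
p_j\le\kappa .
\end{equation}

Write $t=t_j$ and $K=K_j$. Let $Q$ be a uniformly chosen window of block $j$ in $\Lambda$, independent of the stacks. Its parameters are
\[
L=\lambda^{3t},\qquad N=\Theta t,\qquad N^2=Kt .
\]
For large $t_0$, both $Q$ and $\frac12Q$ are tiled by the $s$-boxes, for each $s$ in block $j$. We will show that, with positive probability, the run up to the end of block $j$ contradicts Lemma \ref{lem:rigid} in $Q$. Corollary \ref{cor:noise} is always applied conditionally on $Q$.

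\subsection{The earlier blocks contribute little}
Use a superscript $0$ for the run consisting of blocks $J,\dots,j+1$. We claim that
\begin{equation}\label{eq:background}
\PP\big(u^0(Q)>N^2|Q|\big)\le0.02+o(1).
\end{equation}

Let $Q_k$ be the box concentric with $Q$ with half-sides $2^kL$ and $4^kH$. Its aspect ratio is $N_k=2^kN$, and for large $t_0$ we have $\tau_k=\log_2|Q_k|\le C(t\log\lambda+k)$. Each site lies in $Q_k$ for at most $8^k$ choices of $Q$. So every nonnegative function $F$ determined by the stacks satisfies
\begin{equation}\label{eq:avg}
\E F(Q_k)\le|Q_k|\,\E\|F\|_1/|\Lambda| .
\end{equation}
By \eqref{eq:sizes}, $\E\|u^0\|_1\le16^JN^2|\Lambda|$. Put $k_1=2J+4$. By \eqref{eq:avg} and Markov's inequality, the bound
\begin{equation}\label{eq:ind}
u^0(Q_k)\le N_k^2|Q_k|
\end{equation}
holds for $k=k_1$ with probability at least $0.99$.

The following two statements hold with probability $1-o(1)$.
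\begin{enumerate}
\item[(A)] $\Sigma^0=0$ on $Q_{k_1}$. Indeed, the earlier blocks have at most $C|\Lambda|\lambda^{-8t}$ walkers, while $|Q_{k_1}|=4\cdot8^{k_1}N\lambda^{6t}$. Apply \eqref{eq:avg}.
\item[(B)] For $0\le k\le k_1$, the function $\one_Z-\one_{\cD}$ has average at least $\delta$ on every $m$-cell of $Q_k$. Indeed, the number of cells is fixed and their sides tend to infinity. Apply the mean ergodic theorem to $Z$, and \eqref{eq:debris} and \eqref{eq:avg} to $\cD$.
\end{enumerate}

Let $\eta^{0,k}$ be defined like $\eta^0$, but counting only the first $N_k^2|Q_k|$ vertical steps taken from sites of $Q_k$. As in \eqref{eq:coef}, in the box $Q_k$ we have $[\eta^{0,k}]_2\le N_k^2|Q_k|$ and $[\xi^0]_2+[\xi^0]_8\le C|Q_k|$. By Corollary \ref{cor:noise}, the probability that $\|D_1\xi^0+D_2\eta^{0,k}\|_{Q_k}\ge\varepsilon$ for some $k$ is at most
\begin{equation}\label{eq:Theta}
C\varepsilon^{-2}\sum_{k\ge0}\sqrt{\tau_k/N_k}\le C\varepsilon^{-2}\sqrt{(\log\lambda)/\Theta}.
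\end{equation}
This bound does not involve $J$, so we may choose $\Theta$, before $J$, to make it at most $0.01$.

Outside these exceptional events, suppose \eqref{eq:ind} holds for some $1\le k\le k_1$. Then $\eta^{0,k}=\eta^0$ on $Q_k$. By \eqref{eq:main}, \eqref{eq:holes}, (A) and (B), Lemma \ref{lem:rigid} applies to $u^0,h^0$ in $Q_k$. Since $Q_{k-1}\subset\frac12Q_k$ and $N_k^2|Q_k|=32N_{k-1}^2|Q_{k-1}|$, it gives \eqref{eq:ind} for $k-1$. Downward induction proves \eqref{eq:background}.

\subsection{Block $j$ makes many vertical steps}
From now on $u,h,\xi,\eta,\Sigma$ refer to the run up to the end of block $j$, and sums over $B$ range over the boxes of block $j$ contained in $Q$. Hypothesis (i) of Lemma \ref{lem:rigid} holds on the event (B). By \eqref{eq:sizes} and \eqref{eq:avg}, $\E(u-u^0)(Q)\le N^2|Q|/4$. Together with \eqref{eq:background}, this shows that hypothesis (ii) holds with probability at least $0.95$ for large $t_0$.

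Let $\Phi\,t|Q|$ be the sum of $|B|$ over the boxes with $|Y_B|\ne g_s$. Let $\Phi'\,t|Q|$ be the same sum over the boxes whose walker reaches $|Y_B|=g_s$ in fewer than $g_s^2/1000$ vertical steps. We have $\E\Phi\le2\kappa$ by \eqref{eq:blocked} and \eqref{eq:pj}, and $\E\Phi'\le1/1000$ by Kolmogorov's inequality. So with probability at least $0.96$,
\begin{equation}\label{eq:Phi}
\Phi\le\varepsilon/20\qquad\text{and}\qquad\Phi'\le1/20 .
\end{equation}
On this event, the boxes in $\frac12Q$ counted by neither $\Phi$ nor $\Phi'$ have total area at least $t|Q|/8$. Each contributes at least $K|B|/4000$ vertical steps. Hence
\begin{equation}\label{eq:large}
u(\tfrac12Q)\ge N^2|Q|/32000>10^{-5}N^2|Q| .
\end{equation}

\subsection{The sources of block $j$ are negligible}
It remains to verify hypothesis (iii). Fix an $s$-box $B$, use coordinates centred in it, and write $\ell,g,X,Y$ for $\ell_s,g_s,X_B,Y_B$. Let $p$ and $q$ be the uniform probabilities on $[-\ell,\ell)$ and $[-g,g)$. The contribution of $B$ to $\Sigma$ is
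\begin{align*}
\delta_X\otimes\delta_Y-\delta_0\otimes\delta_0
={}&\big[(\delta_X-p)\otimes(\delta_Y-q)-(\delta_0-p)\otimes(\delta_0-q)\big]\\
&+(\delta_X-\delta_0)\otimes q+p\otimes(\delta_Y-\delta_0).
\end{align*}
Taking primitives in both variables, we write the bracket as $\bn_1\nabla_2b_B$ with $|b_B|\le2\cdot\one_{B+e_2}$.

Let $G_\ell(x,x')$ be the Green function of $-\Delta$ on $(-\ell,\ell)$, extended by zero. It satisfies $0\le G_\ell\le\ell/2$ and $G_\ell(0,x)=(\ell-|x|)_+/2$. For $|X|\le\ell$,
\[
\Delta G_\ell(X,\cdot)=-\delta_X+\frac{\ell+X}{2\ell}\delta_\ell+\frac{\ell-X}{2\ell}\delta_{-\ell}.
\]
Hence $\delta_X-\delta_0=-X\bn p+\Delta\big(G_\ell(0,\cdot)-G_\ell(X,\cdot)\big)$, and similarly for $Y$. Define
\[
a_B=\big(G_\ell(0,\cdot)-G_\ell(X,\cdot)\big)\otimes q,\qquad
d_B=p\otimes\big(G_g(0,\cdot)-G_g(Y,\cdot)\big).
\]
Then $|a_B|\le\one_B/(4K)$ and $|d_B|\le K\one_B/4$. Let $a,b,d$ be the sums of $a_B,b_B,d_B$. On the event (A) we obtain, on $\frac78Q$,
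\begin{equation}\label{eq:Sigma}
\Sigma=-\bn_1\xi'-\bn_2\eta'+\cL(a,b,d),\qquad
\xi'=\sum_B\frac{X_B}{|B|}\one_B,\quad \eta'=\sum_B\frac{Y_B}{|B|}\one_B .
\end{equation}

The block has $t$ scales, so $|a|\le t/K=\Theta^{-2}$ and $|b|\le2t=2N/\Theta$. If $|Y_B|=g_s$, then on $B$ we have
\[
d_B=\frac K4\Big(1-\frac{|y|}{g_s}\Big)=\frac K8+Kw_s(y).
\]
Here $w_s$ is a triangle wave, common to all $s$-boxes, with $|w_s|\le1/8$ and $w_s(y+g_s)=-w_s(y)$. For $s<s'$ the period of $w_s$ divides $g_{s'}$, so these waves are orthogonal in $\ell^2(Q)$. Therefore
\[
\|d-(Kt/8)\one_Q\|_1\le K\sqrt t\,|Q|+K\Phi\,t|Q|=(t^{-1/2}+\Phi)N^2|Q| .
\]
Subtracting this constant does not change $\Delta_2d$ on $\frac78Q$. So on the event \eqref{eq:Phi}, for $\Theta$ and $t_0$ large,
\[
\|\cL(a,b,d)\|_Q\le\Theta^{-2}+2\Theta^{-1}+t^{-1/2}+\varepsilon/20<\varepsilon/5 .
\]

In the order of the run, the $X_B$ and the $Y_B$ are martingale differences. Let $\|\psi\|_2=1$. By Cauchy--Schwarz and \eqref{eq:sizes}, the martingale $\langle\psi,\xi'\rangle$ has quadratic variation at most
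\[
\sum_B\frac{\ell_s^2}{|B|}\,\|\psi\one_B\|_2^2\le\frac t{4K}\le1 .
\]
Likewise $\langle\psi,\eta'\rangle$ has quadratic variation at most $tK/4\le N^2$. So $[\xi']_2+[\xi']_8\le C|Q|$ and $[\eta']_2\le N^2|Q|$.

Let $\tilde\eta$ be defined like $\eta$, but counting only the first $20N^2|Q|$ vertical steps from $Q$. It equals $\eta$ on $Q$ when (ii) holds. By Corollary \ref{cor:noise},
\[
\|D_1\xi+D_2\tilde\eta\|_Q<\varepsilon/5\qquad\text{and}\qquad\|\bn_1\xi'+\bn_2\eta'\|_Q<\varepsilon/5,
\]
except with probability at most $C\varepsilon^{-2}\sqrt{(\log\lambda)/\Theta}$. As in \eqref{eq:Theta}, we take $\Theta$ large enough that this is at most $0.01$. On the intersection of all these events, \eqref{eq:main} and \eqref{eq:Sigma} give hypothesis (iii).

For large $t_0$, hypotheses (i)--(iii) and \eqref{eq:large} therefore hold together with probability greater than $1/2$. This contradicts Lemma \ref{lem:rigid}. Hence $\PP(0\in Z)=0$, which proves Proposition \ref{prop:return} and Theorem \ref{thm:rec}. \qed

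\section{The range: proof of Theorem \ref{thm:range}}

\subsection{Lower bound}
Let $Q$ be a box centred at $0$. Stop $S$ at the first time $T$ when $|x|=L/2$, or $|y|=H/2$, or some column has had $\tau L$ horizontal departures. By optional stopping, this run has $\E\|\rho\|_1\le L^2$ and $\nu:=\E\|u\|_1=\E(S_T\cdot e_2)^2\le H^2$. We claim that
\begin{equation}\label{eq:nu}
\nu\le C(\tau^2L^2+LH).
\end{equation}

Let $\sigma\le1/16$ be a small absolute constant, a power of $\frac12$, and put $r=\tau L/\sigma$. If $r>\sigma H$, then \eqref{eq:nu} follows from $\nu\le H^2$. So assume $r\le\sigma H$.

Apply Lemma \ref{lem:noise} and \eqref{eq:coef}, with $\varepsilon=\sigma$ in (a) and $\theta_0=\tau/\sigma$ in (b). Note also that a point mass is $\bn_1\nabla_2$ of the indicator of a quadrant. Then \eqref{eq:main} becomes $\Delta_2u+\Delta_1\rho=\cL(a,b,d)$ on $\frac78Q$, where
\begin{gather*}
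\|a\|_\infty\le\sigma,\qquad\E\|a\|_2^2\le CL^2,\qquad \E\|d\|_2^2\le C_\sigma\tau^2\nu,\\
\E\|b\|_2^2\le C_\sigma\tau^2L^2+C\sigma\nu+CLH .
\end{gather*}
Use Lemma \ref{lem:energy} with $W=a-\rho$ and $V=u-d$. The stopping rule gives $A\rho\le C\tau L/r=C\sigma$. Where $u>0$ we have $\rho=\chi=1$, and so $\chi(AW-W)+e\ge1-C\sigma\ge\frac12$ there. Thus
\[
\tfrac12\|u\|_1\le C\|W\|_2\|d\|_2+C_\sigma\tau^2\|W\|_2^2+C\|b\|_2^2 .
\]
Since $\E\|W\|_2^2\le CL^2$, taking expectations gives
\[
\tfrac12\nu\le C_\sigma\tau L\sqrt\nu+C_\sigma\tau^2L^2+C\sigma\nu+CLH .
\]
For small $\sigma$ this implies \eqref{eq:nu}.

Now let $0<\lambda\le1$, and suppose $\lambda\sqrt n/\log n\ge64$. Let $H$ and $L$ be the largest powers of two not exceeding $\sqrt n$ and $\lambda\sqrt n/\log n$ respectively. By \eqref{eq:nu}, $\nu\le\E T\le C\lambda n$. Each of the following events therefore has probability at most $C\lambda$.
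\begin{itemize}
\item $T>n$, or $|S_T\cdot e_2|=H/2$. This is Markov's inequality.
\item Some column has $\tau L$ horizontal departures by time $T$. The horizontal steps form a simple random walk, and each of its visits to a point is the last before it reaches $\pm L/2$ with conditional probability at least $1/L$. So the probability is at most $CLe^{-\tau}\le C/H\le C\lambda$.
\item The walk reaches $|x|=L/2$ within $\lambda L^2$ horizontal steps. This is Kolmogorov's inequality.
\end{itemize}
Outside these events $R_n>\lambda L^2$. Hence
\[
\PP\big(R_n\le2^{-12}\lambda^3n/\log^2n\big)\le C\lambda .
\]
If $\lambda\sqrt n/\log n<64$ this holds trivially, because $R_n\ge1$. The tail bound of Theorem \ref{thm:range} follows, and with it the lower bound on $\E R_n$. It also gives $\PP(R_{2^k}\le2^k/k^6)\le Ck^{-4/3}$. By the Borel--Cantelli lemma, monotonicity and $R_n\le n$, we get $\log R_n/\log n\to1$ almost surely.

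\subsection{Upper bound}
Consider the run formed by the first $n$ steps of $S$. Put $\mu=\E R_n$, $t=\log n$ and $\theta=\sigma t$, where $\sigma$ is a small constant. We may assume that $n$ is large, and in particular that $\theta\ge1$. The constants $c,C$ below do not depend on $\sigma$. Norms of functions on $\R^2$ refer to Lebesgue measure.

Let $p_s(w)=(4\pi s)^{-1}e^{-|w|^2/4s}$ and $F=\int_1^{\sqrt n}p_s\,ds$. Then
\[
\hat F(\omega)=\frac{e^{-|\omega|^2}-e^{-\sqrt n|\omega|^2}}{|\omega|^2},\qquad
|\nabla F(w)|\le\frac{Ce^{-|w|^2/(4\sqrt n)}}{1+|w|}.
\]
By Plancherel's theorem,
\[
\|F\|_2^2\le C\sqrt n,\qquad \|\partial_2F\|_2^2\le Ct,\qquad \|F(\cdot+e_1)-F(\cdot-e_1)\|_2^2\ge ct .
\]
For $z=(x,y)$ write $\tilde z=(x,y/\theta)$. For $w\in\R^2$ put $f_w(z)=F(\tilde z-w)$ and $g(w)=\langle D_1f_w,\xi\rangle$. Testing \eqref{eq:main} against $f_w$ gives $g=g_0-g_1-g_2-g_3$, where
\[
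g_0=2\langle f_w,\Sigma\rangle,\quad g_1=\langle D_2f_w,\eta\rangle,\quad
g_2=\langle\Delta_1f_w,\rho\rangle,\quad g_3=\langle\Delta_2f_w,u\rangle .
\]

By orthogonality of martingale increments, $\E\|g\|_2^2\ge ct\mu$. A unit square contains at most $C\theta$ points $\tilde z$, and $\rho\le1$. So the gradient bound shows that the quadratic variation of $g(w)$ is at most $C\theta t$. By BDG, $\E\|g\|_4^4\le C_2\theta t\,\E\|g\|_2^2$ for an absolute constant $C_2$. With $M^2=2C_2\theta t$ we get
\begin{equation}\label{eq:trunc}
\E\int\min(g^2,M^2)\ge\E\int\big(g^2-g^4/M^2\big)\ge ct\mu .
\end{equation}

On the other hand, $\|g_0\|_2^2\le C\sqrt n$ and $\E\|g_1\|_2^2\le Cnt/\theta^2$. A second difference is an average of second derivatives, so $g_2=\partial_1^2F*\nu_1$ and $g_3=\partial_2^2F*\nu_2$ for positive measures $\nu_1,\nu_2$. Here $\nu_1$ has total mass $R_n$ and gives mass at most $C\theta$ to each unit square, while $\nu_2$ has total mass at most $n/\theta^2$.

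We have $\partial_i^2F=T_i(p_1-p_{\sqrt n})$, where $T_i$ is the Fourier multiplier $-\omega_i^2/|\omega|^2$. This operator is bounded on $L^2$ and satisfies $|\{|T_if|>x\}|\le C\|f\|_1/x$ \cite[Chapter II]{St}. For $s\ge1$ we have $\|p_s*\nu_1\|_2^2\le R_n\|p_s*\nu_1\|_\infty\le C\theta R_n$. Hence
\[
\E\|g_2\|_2^2\le C\theta\mu,\qquad
\int\min(g_3^2,M^2)=\int_0^M2x\,|\{|g_3|>x\}|\,dx\le CMn/\theta^2 .
\]
Comparing with \eqref{eq:trunc},
\[
ct\mu\le C\Big(\sqrt n+\frac{nt}{\theta^2}+\theta\mu+\frac{n\sqrt{\theta t}}{\theta^2}\Big).
\]
Choose $\sigma$ so small that $C\theta\mu\le ct\mu/2$. Then $\mu\le C_\sigma n/t^2$, which completes the proof of Theorem \ref{thm:range}. \qed

\end{document}
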